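# Oblivious Pivot Selection: Monotone Formulas for the Median Have Size Ω(n^{5/2})

Claude

*Autonomous unpublished manuscript*

**Abstract.** *Oblivious* algorithms for selection and sorting fix their comparisons in advance and touch the keys only through min and max. A min-max expression for the median of $n$ keys is the same object as a monotone Boolean formula for majority. Valiant showed that size $O(n^{5.3})$ suffices, and Khrapchenko proved a lower bound of $\Omega(n^2)$ in 1971. We raise the lower bound to $\Omega(n^{5/2})$. Consequently, monotone circuits for majority have depth at least $\frac52\log n-O(1)$. The bound is robust: on a random input, an expression with $L$ leaves returns any given central rank with probability $O(L^{2/5}/n)$. The proof shows that the moment of order $5/2$ of the sensitivity is subadditive when monotone functions are combined by AND or OR. With a second potential function we show that sorting networks need $(1.24-o(1))\,n\log n$ comparators, improving the constant $1.12$ of Kahale et al.

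## 1. Introduction

Quicksort consists of two tasks, choosing pivots and partitioning around them. For two pivots, Aumüller and Dietzfelbinger [3] found the best way to do the second task. It leads to $1.8\,n\ln n+O(n)$ comparisons on average. (We write $\ln$ for the natural and $\log$ for the binary logarithm.)

Two further findings of theirs are our starting point. Well-placed pivots are valuable: given the keys of rank $n/4$ and $n/2$ for free, a very simple partitioning rule attains the leading term $n\log n$ of the information bound. Adaptivity is valuable too: every strategy that fixes in advance which pivot a key meets first costs $2n\ln n+O(n)$. Such strategies still branch on the outcomes of comparisons. We ask what the two tasks cost when there is no branching at all.

A branch-free pivot rule can be written as a *min-max expression*. For example, $\max(\min(a,b),\min(c,\max(a,b)))$ is the median of three keys. The *size* of an expression is its number of leaves, here 5. On bits, min and max are AND and OR. So an expression for the $k$-th largest key is a monotone formula for the threshold function "at least $k$ ones", and the median corresponds to majority.

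The optimal size of such formulas is an old question. The sorting network of Ajtai, Komlós, and Szemerédi [1] gives polynomial size. Valiant [12] obtained size $O(n^{5.3})$ for majority by a probabilistic construction. Boppana [4] showed that its amplification steps are optimal among *read-once* formulas, in which no variable is repeated. For unrestricted monotone formulas, Khrapchenko's method [8] gives the lower bound $k(n-k+1)$. Radhakrishnan [11] proved $\lfloor k/2\rfloor\, n\log\frac{n}{k-1}$ for $2\le k\le n/2$. For the median both bounds are $\Theta(n^2)$, and we know of no earlier bound of higher order.

We prove that for $k\le(n+1)/2$ every expression for the $k$-th largest key has size

$$L\ \ge\ \frac{n\,k^{3/2}}{1026}. \tag{1}$$

For the median this is $\Omega(n^{5/2})$. If intermediate results may be reused, (1) becomes a bound on the number of parallel steps, which rises from $2\log n$ to $\frac52\log n$, up to an additive constant.

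Two observations drive the proof. First, Khrapchenko's argument looks only at the edges between the two middle layers of the Boolean cube. On these layers majority agrees with parity or its negation, which has formulas of size $O(n^2)$ if negations are allowed. An improvement must therefore use monotonicity, and we do this by looking at *squares* in place of edges. Suppose an OR gate gains sensitivity at a point because both of its inputs can be switched on there. Then monotonicity forces sensitive edges one layer higher, which the gate hides. We show in Section 3 that these hidden edges pay for the gain. For every monotone formula with $L$ leaves that computes a function $f$, this gives

$$\mathrm E\big(s_f^{5/2}\big)\le L, \tag{2}$$

where $s_f$ is the sensitivity of $f$ at a uniformly random point. Khrapchenko's inequality, by comparison, is $\mathrm E(s_f)^2\le L$.

Second, a square spans only three consecutive layers. Inequality (2) by itself yields just $\Omega(n^2)$ for majority, because only a fraction $\Theta(n^{-1/2})$ of the points are sensitive. But its proof tolerates weights that decay geometrically with the distance from the middle layer. In Section 5 such weights recover the missing factor $\sqrt n$.

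Section 4 compares (2) with known pivot rules. In Section 6 we turn to oblivious partitioning and sorting. Van Voorhis [13] proved that sorting networks need about $n\log n$ comparators, and Kahale et al. [6] raised the constant to $1.12$, the best value known to us. We obtain $1+1/(6\ln2)=1.2404\ldots$.

Our interest is in exponents and leading terms. The constant in (1) is poor, and (1) beats the quadratic bound only for large $n$.

## 2. Basic Approach to Analyzing Min-Max Expressions

An expression is a binary tree whose leaves are labeled with input positions and whose inner nodes are labeled min or max. Let $f\colon\{0,1\}^n\to\{0,1\}$ be the monotone function that it computes on bits. Comparing with a threshold commutes with min and max. So on keys $a_1,\dots,a_n$, and for every $t$,

$$\text{the output is at least } t\iff f\big([a_1\ge t],\dots,[a_n\ge t]\big)=1. \tag{3}$$

We also allow leaves labeled with the constants 0 and 1. They do not count towards the size.

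For $v\in\{0,1\}^n$ let $|v|$ be its number of ones. An *upper neighbor* of $v$ arises by changing a zero into a one, and a *lower neighbor* by the opposite change. The *sensitivity* $s_f(v)$ is the number of neighbors $v'$ with $f(v')\ne f(v)$. If $f$ is monotone, these are all upper neighbors when $f(v)=0$, and all lower neighbors when $f(v)=1$.

Fix $\lambda=257/256$. We call positive weights $\omega_0,\dots,\omega_n$ *smooth* if $1/\lambda\le\omega_{j+1}/\omega_j\le\lambda$ for all $j$. Given smooth weights, we write $\omega(v)=\omega_{|v|}$ and define the potential

$$\Phi(f)=\sum_{v\in\{0,1\}^n}\omega(v)\,s_f(v)^{5/2}.$$

A constant has potential $0$, and a single variable has potential $\sum_v\omega(v)$. We follow the classical pattern of formal complexity measures (see [14]). If the potential of a gate never exceeds the sum of the potentials of its inputs, then $\Phi$ bounds the number of leaves. So it suffices to study one gate.

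## 3. Analyzing a Single Gate

We begin with the numerical inequality that determines the exponent. For $p,q\ge0$ and $A,B>0$ let

$$T(p,q,A,B)=\frac{p^{3/2}+B^{3/2}}{A}+\frac{q^{3/2}+A^{3/2}}{B}.$$

**Lemma 3.1.** *We have $T(p,q,A,B)\ge 54^{1/3}\sqrt{(p+q)/2}$.*

*Proof.* Write $A=mr$ and $B=m/r$ with $m,r>0$. Then $T=X/m+Y\sqrt m$, where

$$X=p^{3/2}/r+q^{3/2}r,\qquad Y=r^{5/2}+r^{-5/2}.$$

The inequality of arithmetic and geometric means, applied to $X/m$ and two copies of $Y\sqrt m/2$, gives $T^3\ge\frac{27}{4}XY^2$.

Let $t=r^2+r^{-2}$, so that $Y\ge t\ge2$. By Hölder's inequality,

$$p+q=(p^{3/2}/r)^{2/3}(r^2)^{1/3}+(q^{3/2}r)^{2/3}(r^{-2})^{1/3}\le X^{2/3}t^{1/3}.$$

Hence $XY^2\ge(p+q)^{3/2}t^{3/2}\ge8\big((p+q)/2\big)^{3/2}$. It follows that $T^3\ge54\big((p+q)/2\big)^{3/2}$. ∎

**Lemma 3.2.** *For all smooth weights and all monotone functions $f$ and $g$,*

$$\Phi(f\vee g)\le\Phi(f)+\Phi(g)\qquad\text{and}\qquad\Phi(f\wedge g)\le\Phi(f)+\Phi(g).$$

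*Proof.* We first treat $f\vee g$. Put

$$\Delta(v)=s_f(v)^{5/2}+s_g(v)^{5/2}-s_{f\vee g}(v)^{5/2}.$$

We must show that $\sum_v\omega(v)\Delta(v)\ge0$. Split the cube into the four classes $V_{ij}=\{v: f(v)=i,\ g(v)=j\}$.

A *mixed square* consists of a point $z\in V_{00}$, an upper neighbor $x\in V_{10}$ of $z$, an upper neighbor $y\in V_{01}$ of $z$, and the common upper neighbor $u$ of $x$ and $y$. By monotonicity, $u\in V_{11}$. See Figure 1.

```
                 u  (f=1, g=1)
               /   \
 (f=1, g=0)   x     y   (f=0, g=1)
               \   /
                 z  (f=0, g=0)
```

*Figure 1. A mixed square. The edge from y to u is sensitive for f, and the edge from x to u is sensitive for g. Neither is sensitive for f ∨ g.*

Sums $\sum_\square$ run over all mixed squares, with corners named as in the figure. We bound both the deficit on $V_{00}$ and the surplus on the other classes by such a sum.

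*The deficit.* Let $z\in V_{00}$ have $a$, $b$, and $c$ upper neighbors in $V_{10}$, $V_{01}$, and $V_{11}$, respectively. Then

$$s_f(z)=a+c,\qquad s_g(z)=b+c,\qquad s_{f\vee g}(z)=a+b+c.$$

The function $\psi(t)=t^{5/2}$ has the concave second derivative $\psi''(t)=\frac{15}4\sqrt t$. Using $\psi(c)\ge0$ and then Jensen's inequality, we get

$$\begin{aligned}-\Delta(z)&\le\psi(c+a+b)-\psi(c+a)-\psi(c+b)+\psi(c)\\&=\int_0^a\!\!\int_0^b\psi''(c+\alpha+\beta)\,d\beta\,d\alpha\ \le\ ab\cdot\frac{15}{4}\sqrt{c+\frac{a+b}{2}}.\end{aligned}$$

Exactly $ab$ mixed squares have bottom corner $z$, and $c+\frac{a+b}2=\frac{s_f(z)+s_g(z)}2$. Therefore

$$-\sum_{z\in V_{00}}\omega(z)\Delta(z)\le\frac{15}{4}\sum_\square\omega(z)\sqrt{\frac{s_f(z)+s_g(z)}{2}}. \tag{4}$$

*The surplus.* Let $y\in V_{01}$. All lower neighbors of $y$ have $f=0$, so $s_{f\vee g}(y)=s_g(y)$. This gives $\Delta(y)=s_f(y)^{5/2}$. In the same way, $\Delta(x)=s_g(x)^{5/2}$ for $x\in V_{10}$.

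Let $u\in V_{11}$ have $A(u)$, $B(u)$, and $C(u)$ lower neighbors in $V_{10}$, $V_{01}$, and $V_{00}$, respectively. Since $\psi$ is increasing and superadditive,

$$\Delta(u)=\psi\big(B(u)+C(u)\big)+\psi\big(A(u)+C(u)\big)-\psi\big(C(u)\big)\ge A(u)^{5/2}+B(u)^{5/2}.$$

Let $\mathcal E_f$ be the set of edges between $V_{01}$ and $V_{11}$. A point $y\in V_{01}$ lies on exactly $s_f(y)$ of them, and a point $u\in V_{11}$ lies on exactly $B(u)$. Let $\mathcal E_g$ be the set of edges between $V_{10}$ and $V_{11}$. For these the corresponding numbers are $s_g(x)$ and $A(u)$. Spreading the surplus evenly over the edges, we obtain

$$\begin{aligned}\sum_{v\notin V_{00}}\omega(v)\Delta(v)\ \ge{}&\sum_{(y,u)\in\mathcal E_f}\Big(\omega(y)s_f(y)^{3/2}+\omega(u)B(u)^{3/2}\Big)\\&+\sum_{(x,u)\in\mathcal E_g}\Big(\omega(x)s_g(x)^{3/2}+\omega(u)A(u)^{3/2}\Big).\end{aligned} \tag{5}$$

Every mixed square contains one edge of $\mathcal E_f$ and one edge of $\mathcal E_g$, and it is determined by $x$, $y$, and $u$. So an edge $(y,u)\in\mathcal E_f$ lies in at most $A(u)$ mixed squares, and an edge $(x,u)\in\mathcal E_g$ lies in at most $B(u)$. The right-hand side of (5) is thus at least

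$$\sum_\square\left(\frac{\omega(y)s_f(y)^{3/2}+\omega(u)B(u)^{3/2}}{A(u)}+\frac{\omega(x)s_g(x)^{3/2}+\omega(u)A(u)^{3/2}}{B(u)}\right). \tag{6}$$

In every mixed square we have $s_f(y)\ge s_f(z)$. To see this, suppose that setting coordinate $i$ of $z$ to one makes $f$ equal to $1$. Since $f(y)=0$, this is not the coordinate in which $y$ differs from $z$, so it is zero in $y$ as well. Setting it to one in $y$ makes $f$ equal to $1$, by monotonicity. Likewise $s_g(x)\ge s_g(z)$.

By smoothness, $\omega(x)$, $\omega(y)$, and $\omega(u)$ are all at least $\omega(z)/\lambda^2$. So (5), (6), and Lemma 3.1 give

$$\begin{aligned}\sum_{v\notin V_{00}}\omega(v)\Delta(v)&\ge\frac1{\lambda^2}\sum_\square\omega(z)\,T\big(s_f(z),s_g(z),A(u),B(u)\big)\\&\ge\frac{54^{1/3}}{\lambda^2}\sum_\square\omega(z)\sqrt{\frac{s_f(z)+s_g(z)}2}.\end{aligned} \tag{7}$$

We have $\lambda^6<1.0237<1.024=54\cdot(4/15)^3$, which means that $54^{1/3}/\lambda^2>15/4$. Hence the surplus (7) covers the deficit (4), and the first inequality is proved.

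For the second inequality let $\bar v$ be the complement of $v$, and put $f^*(v)=1-f(\bar v)$. The function $f^*$ is monotone, $s_{f^*}(v)=s_f(\bar v)$, and $(f\wedge g)^*=f^*\vee g^*$. The reversed weights $\omega_n,\dots,\omega_0$ are smooth, so the first inequality applies to $f^*$ and $g^*$ with these weights. ∎

**Theorem 3.3.** *Let $f$ be computed by a monotone formula of size $L$. For all smooth weights,*

$$\Phi(f)\le L\sum_v\omega(v).$$

*In particular, at a uniformly random point, $\mathrm E(s_f^{5/2})\le L$ and $\mathrm E(s_f)\le L^{2/5}$.*

*Proof.* The first statement follows from Lemma 3.2 by induction on the formula. For the second, take $\omega_j=2^{-n}$ for all $j$ and apply Jensen's inequality. ∎

## 4. Analysis of Some Known Pivot Rules

The *average sensitivity* $\mathrm E(s_f)$ measures how sharply a rule concentrates near the middle. If the keys are independent and uniform in $[0,1]$, it equals the density of the output at $1/2$. The examples below show how much room Theorem 3.3 leaves. They are not used later.

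*Iterated median of three.* Take the median of three medians of three, and so on, for $d$ levels. The expression has $L=5^d$ leaves. Each of the $3^d$ variables is sensitive with probability $2^{-d}$. So the average sensitivity is $(3/2)^d=L^{0.251\ldots}$.

*Read-once rules.* Valiant's construction [12] iterates $\max(\min(a,b),\min(c,d))$. At its fixed point the slope grows as $L^{\log(\sqrt5-1)}=L^{0.305\ldots}$. Boppana [4] showed that no read-once formula has a larger exponent. His induction needs the two inputs of a gate to be independent, whereas Theorem 3.3 allows arbitrary repetitions of variables.

*The maximum of two keys.* For $x_1\vee x_2$ the four points have sensitivities $2,1,1,0$. With an exponent $\gamma$ in place of $5/2$, and equal weights, Lemma 3.2 would say that $2^\gamma+2\le8$. So a potential of this form cannot work for $\gamma>\log6=2.584\ldots$.

## 5. Choosing a Pivot of Prescribed Rank

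We now prove (1), in a form that also covers rules that are only sometimes correct.

**Theorem 5.1.** *Let $1\le k\le(n+1)/2$. Apply an expression of size $L$ to a uniformly random permutation of $\{1,\dots,n\}$, and let $P$ be the probability that it returns $k$. Then*

$$L\ \ge\ \frac{P^{5/2}\,n\,k^{3/2}}{1026}.$$

*The same holds if $P$ is the probability that it returns $n+1-k$.*

*Proof.* The last sentence follows from the rest by exchanging min and max.

Let $I$ be the set of positions that hold the keys $1,\dots,2k-1$, and condition on $I$. Replace every leaf whose position is outside $I$ by the constant $1$. This leaves a monotone formula on $2k-1$ variables. Let $L_I$ be its size and $f_I$ the function it computes.

Define the points $z=([a_i\ge k+1])_{i\in I}$ and $y=([a_i\ge k])_{i\in I}$. All keys outside $I$ are at least $k+1$. So by (3) the expression returns $k$ exactly if $f_I(z)=0$ and $f_I(y)=1$. The point $z$ is uniform among the points with $k-1$ ones. Given $z$, the point $y$ is uniform among its $k$ upper neighbors. Therefore

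$$\Pr(\text{output}=k\mid I)\le\frac1k\,\mathrm E\big(s_{f_I}(z)\mid I\big)\le\frac1k\,\mathrm E\big(s_{f_I}(z)^{5/2}\mid I\big)^{2/5}. \tag{8}$$

On the cube of dimension $2k-1$ we use the smooth weights

$$\omega_j=\lambda^{-|j-(k-1)|}\Big/\binom{2k-1}{k-1}.$$

No layer has more than $\binom{2k-1}{k-1}$ points. Hence

$$\sum_v\omega(v)\le\sum_{i\in\mathbb Z}\lambda^{-|i|}=\frac{\lambda+1}{\lambda-1}=513.$$

The contribution of layer $k-1$ to $\Phi(f_I)$ is exactly the last expectation in (8). By Theorem 3.3, this expectation is at most $513\,L_I$.

Each position belongs to $I$ with probability $(2k-1)/n$, so $\mathrm E(L_I)\le2kL/n$. We average (8) over $I$ and use the concavity of $t^{2/5}$. This gives

$$P\le\frac1k\left(\frac{1026\,kL}{n}\right)^{2/5},$$

which is the claimed inequality. ∎

**Corollary 5.2.** *For $k\le(n+1)/2$, every monotone formula for the threshold function "at least $k$ ones" has size at least $nk^{3/2}/1026$. Every monotone formula for majority has size $\Omega(n^{5/2})$. Every monotone circuit for majority with gates of fan-in two has depth at least $\frac52\log n-O(1)$.*

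*Proof.* By (3), such a formula always returns the $k$-th largest key when it is read as an expression. So Theorem 5.1 applies with $P=1$. A circuit of depth $D$ unfolds into a formula with at most $2^D$ leaves. ∎

By the theorem of Karchmer and Wigderson [7], the depth bound has an equivalent form. Suppose two players hold subsets of $\{1,\dots,2k-1\}$, each of size $k$. Then they must exchange $\frac52\log k-O(1)$ bits in the worst case to find a common element deterministically.

Quicksort needs only a pivot close to the desired rank. Theorem 5.1 covers this case too.

**Corollary 5.3.** *On a random permutation, an expression of size $L$ returns any given rank between $n/4$ and $3n/4$ with probability at most $37L^{2/5}/n$. Let $1/n\le\delta\le1/4$. If its output is within $\delta n$ of $n/2$ with probability at least $1/2$, then $L=\Omega(\delta^{-5/2})$.*

*Proof.* Apply Theorem 5.1 with $k\ge n/4$, and note that $(8\cdot1026)^{2/5}<37$. For the second statement, sum over the at most $3\delta n$ ranks in question. ∎

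An algorithm that may branch achieves this accuracy with $O(\delta^{-2})$ comparisons, by selecting the median of a sample.

## 6. Partitioning and Sorting with Comparator Networks

A *comparator* has two inputs and two outputs, their minimum and their maximum. A *comparator network* is an acyclic arrangement of comparators in which every value is used once. Let $S(n)$ be the least number of comparators in a network that sorts $n$ keys (see [9, Section 5.3.4]).

We analyze a sorting network as we would analyze quicksort. Call each key small or large, encoded by the bit 0 or 1. A comparator that receives different bits is charged to partitioning, and the others are charged to the two subproblems. To our knowledge, counting comparators in this way is also the route of Kahale et al. [6]. What we add is a potential of the marginal probabilities, of the kind used to study the polarization of erasure channels [2].

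Let $h$ be the binary entropy function, and put

$$\varphi(p)=h(p)+\frac{2}{3\ln2}\,p(1-p),\qquad c=\varphi(1/2)=1+\frac1{6\ln2}.$$

The function $\varphi$ is concave, and it vanishes at $0$ and $1$.

**Lemma 6.1.** *Let $X$ and $Y$ be random bits with $\mathrm E(XY)\ge\mathrm E(X)\mathrm E(Y)$. Then*

$$\varphi(\mathrm E X)+\varphi(\mathrm E Y)-\varphi\big(\mathrm E\min(X,Y)\big)-\varphi\big(\mathrm E\max(X,Y)\big)\le\Pr(X\ne Y).$$

*Proof.* Let $p=\mathrm EX$, $q=\mathrm EY$, and $t=\mathrm E(XY)$. The left-hand side minus the right-hand side equals

$$\varphi(p)+\varphi(q)-\varphi(t)-\varphi(p+q-t)-(p+q-2t).$$

This is convex in $t$ on the interval $[pq,\min(p,q)]$. At the right endpoint it equals $-|p-q|$. So we may assume that $t=pq$, that is, that $X$ and $Y$ are independent.

Put $a=pq$, $b=(1-p)(1-q)$, $A=p(1-q)$, and $B=q(1-p)$. Then $AB=ab$, and $D:=\Pr(X\ne Y)=A+B=1-a-b$. If $D=0$, the claim is trivial, so assume $D>0$.

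Passing from $(X,Y)$ to their minimum and maximum lowers the sum of the two variances by $2AB$. By the chain rule, it lowers the sum of the two entropies by $D\,h(A/D)-J$. Here $J$ is the mutual information of the minimum and the maximum:

$$J\ln2=D\ln D-(1-a)\ln(1-a)-(1-b)\ln(1-b)=\int_0^a\!\!\int_0^b\frac{d\beta\,d\alpha}{1-\alpha-\beta}.$$

Thus we must prove that

$$D\big(1-h(A/D)\big)\ln2+J\ln2\ \ge\ \tfrac43\,ab. \tag{9}$$

Let $\sigma=a+b$. Jensen's inequality gives $J\ln2\ge ab/(1-\sigma/2)$. This proves (9) if $\sigma\ge1/2$.

If $\sigma<1/2$, it remains to cover

$$\frac43ab-\frac{ab}{1-\sigma/2}=\frac{ab\,(1-2\sigma)}{3(1-\sigma/2)}\le\frac{1-2\sigma}2.$$

By Pinsker's inequality, the first term of (9) is at least $(A-B)^2/(2D)$. This suffices, because $D\le1$ and

$$(A-B)^2=D^2-4ab\ge(1-\sigma)^2-\sigma^2=1-2\sigma.\qquad∎$$

**Lemma 6.2.** *Give $n$ independent fair bits to a sorting network. The expected number of comparators that receive different bits is at least $cn-o(n)$, where the error term does not depend on the network.*

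*Proof.* Process the comparators one at a time, and follow the sum of $\varphi(\Pr(\text{value}=1))$ over the $n$ current values. Initially this sum is $cn$.

At the end, output number $j$ from the top is $1$ exactly if the input has at least $j$ ones. For $|j-n/2|>n^{2/3}$, Chebyshev's inequality shows that the probability of this event is within $O(n^{-1/3})$ of $0$ or $1$. So the final sum is $o(n)$.

Every value in the network is a monotone function of the input bits. Harris's inequality [5] states that monotone increasing functions $X$ and $Y$ of independent bits satisfy $\mathrm E(XY)\ge\mathrm E(X)\mathrm E(Y)$. By Lemma 6.1, each comparator therefore lowers the sum by at most the probability that it receives different bits. ∎

**Theorem 6.3.** *We have $S(n)\ge(c-o(1))\,n\log n$, where $c=1.2404\ldots$.*

*Proof.* Take an optimal network, and fix an input of bits with $M$ ones. Replace the ones by arbitrary large keys and the zeros by arbitrary small keys. A comparator that receives different bits then acts as a fixed connection. The comparators that receive two ones sort the $M$ large keys, so there are at least $S(M)$ of them. Likewise, at least $S(n-M)$ comparators receive two zeros.

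Fix $0<c'<c$. By Lemma 6.2 there is an $n_0\ge2$ such that for all $n\ge n_0$,

$$S(n)\ge c'n+\mathrm E\big(S(M)+S(n-M)\big), \tag{10}$$

where $M$ is binomial with parameters $n$ and $1/2$.

Define $R(0)=0$ and $R(n)=S(n)-c'n\log(n/n_0)$ for $n\ge1$. Then $R(n)\ge0$ for $n<n_0$. By convexity,

$$M\log M+(n-M)\log(n-M)\ge n\log n-n.$$

So (10) implies $R(n)\ge\mathrm E\big(R(M)+R(n-M)\big)$ for $n\ge n_0$. If $R$ is nonnegative below $n$, the right-hand side is at least $2^{1-n}R(n)$, which forces $R(n)\ge0$. By induction, $S(n)\ge c'n\log(n/n_0)$ for all $n\ge1$. Since $c'<c$ was arbitrary, the theorem follows. ∎

## 7. Conclusion and Open Questions

We have shown that a min-max expression for the median, or equivalently a monotone formula for majority, has size $\Omega(n^{5/2})$. This remains true if the expression only has to succeed with constant probability on a random input. We have also raised the lower bound for sorting networks to $(1.24-o(1))\,n\log n$ comparators.

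Neither bound is known to be tight. The optimal exponent for majority lies between $2.5$ and $5.3$, and by Section 4 our potential cannot pass $\log6$. Going further will require more than moments of the sensitivity, perhaps a potential that sees subcubes of higher dimension. A concrete question is whether Boppana's exponent $0.305\ldots$ bounds the average sensitivity of all monotone formulas. It is close in spirit to the question of Paterson and Zwick [10] whether monotone formulas shrink under random restrictions as fast as read-once formulas do. Finally, Lemma 3.2 depends on monotonicity, so our method says nothing about formulas with negations.
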